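# Quasi-polynomial χ-bounds for excluding a path or the subdivisions of a tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gyárfás proved in 1987 that graphs with no induced $t$-vertex path satisfy $\chi\le (t-1)^{\omega-1}$. For every $t\ge7$, all known bounds have remained exponential in $\omega$. We prove that $\chi\le\omega^{O(t^2\log\omega)}$ for every $t$. More generally, for every forest $T$, graphs with no induced subdivision of $T$ satisfy $\chi\le \omega^{O_T(\log\omega)}$. The proofs are elementary and self-contained.

## 1. Introduction

Graphs are finite and simple, and logarithms are to base 2. A graph is *$H$-free* if it has no induced subgraph isomorphic to $H$. We write $P_t$ for the path on $t$ vertices.

How large can the chromatic number $\chi$ of a $P_t$-free graph be in terms of its clique number $\omega$? The question goes back to Gyárfás [4]. Esperet, Lemoine, Maffray and Morel [2] asked whether the answer is polynomial. The problem has motivated much work on subclasses, such as Huang's optimal bound for $(P_7,C_4,C_5)$-free graphs [5] and the linear bound of Nguyen and Oum for $(P_t,C_4)$-free graphs [11].

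When only the path is excluded, the best previous results are as follows.

* For $t\le4$ the graphs are perfect.
* For $t=5$, Scott, Seymour and Spirkl [15] proved a quasi-polynomial bound, and Nguyen [9] then proved a polynomial bound.
* For $t=6$, Huang, Zhou and Zhou [6] recently proved a quasi-polynomial bound.
* For $t\ge7$, only exponential bounds were known. Gyárfás [4] proved $\chi\le(t-1)^{\omega-1}$. Gravier, Hoàng and Maffray [3] lowered the base to $t-2$, and Oum [13] lowered it to $t-3$.

The Erdős–Hajnal conjecture has recently been proved for all paths [7, 10], but that theorem does not bound $\chi$ in terms of $\omega$.

We give a quasi-polynomial bound for every path.

**Theorem 1.** *There is an absolute constant $C$ such that, for every $t$, every $P_t$-free graph $G$ with clique number $\omega\ge2$ satisfies*
$$\chi(G)\le \omega^{Ct^2\log\omega}.$$

The method is not limited to paths. Call a graph *$T$-subdivision-free* if none of its induced subgraphs is a subdivision of $T$, where $T$ counts as a subdivision of itself. Scott [14] proved that such graphs are $\chi$-bounded for every tree $T$. This is the topological form of the Gyárfás–Sumner conjecture. His proof gives a super-exponential bound, and to our knowledge no subexponential bound was known for general $T$.

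**Theorem 2.** *For every forest $T$ there is a constant $C_T$ such that every $T$-subdivision-free graph $G$ with clique number $\omega\ge2$ satisfies $\chi(G)\le\omega^{C_T\log\omega}$.*

If every component of $T$ is a path or a subdivided star, then every subdivision of $T$ contains $T$ as an induced subgraph. For these forests, Theorem 2 therefore applies to all $T$-free graphs. In the terminology of [12], they are all *near-Esperet*.

Both theorems follow from a statement with only polynomial loss. For a vertex set $K$, let $C(K)$ be the set of vertices adjacent to every vertex of $K$. We write $\chi(X)$ for $\chi(G[X])$.

**Theorem 3.** *For every forest $T$ there is an integer $c$ with the following property. Let $G$ be $T$-subdivision-free, let $q\ge\max(2,\omega(G))$ be an integer, and let $m\ge1$. If $\chi(G)>q^cm$, then there is $X\subseteq V(G)$ with $\chi(X)>m$ such that*
$$\chi(C(K))>m\qquad\text{for every }K\subseteq X\text{ with }|K|\le q .$$
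*For $T=P_t$ one can take $c=O(t^2)$.*

Let $K_d(s)$ be the complete $d$-partite graph with parts of size $s$. Nguyen, Scott and Seymour [12] proved that, for fixed $t$ and $d$, the chromatic number of a $P_t$-free graph with no $K_d(s)$ subgraph is at most polynomial in $s$. Theorem 3 extends this to subdivisions of any forest, with an exponent logarithmic in $d$.

**Corollary 4.** *Let $T$ and $c$ be as in Theorem 3, and let $d\ge2$ and $s\ge1$. If $G$ is $T$-subdivision-free and has no subgraph (induced or not) isomorphic to $K_d(s)$, then $\chi(G)\le s\,(ds)^{c\lceil\log d\rceil}$.*

*Proof.* Put $q=ds$, so that $q>\omega(G)$, and put $d_i=\min(2^i,d)$. We show by induction on $i$ that every induced subgraph with chromatic number greater than $sq^{ci}$ has a $K_{d_i}(s)$ subgraph. This is trivial for $i=0$.

For the step from $i$ to $i+1$, apply Theorem 3 to the induced subgraph with $m=sq^{ci}$. By induction, the resulting set $X$ contains a copy $K$ of $K_{d_i}(s)$, and $|K|\le q$. Again by induction, $C(K)$ contains another copy. Together the two copies contain $K_{d_{i+1}}(s)$.

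Now take $i=\lceil\log d\rceil$. ∎

Taking $s=1$ and $d=\omega+1$ gives $\chi(G)\le(\omega+1)^{c\lceil\log(\omega+1)\rceil}\le\omega^{4c\log\omega}$ for $\omega\ge2$. So Theorems 1 and 2 follow from Theorem 3, which we prove in the rest of the paper.

We do not obtain a polynomial bound. That question remains open for $P_t$ with $t\ge6$.

### Outline and credit

Gyárfás's argument grows an induced path using connectivity. It gives no control over the next vertex, which may be adjacent to almost everything that remains. We instead choose every vertex from a set of large chromatic number. If Theorem 3 fails, such a choice can always keep a large non-neighbourhood in a few prescribed large sets (Lemma 6).

The main new step (Lemmas 7 and 8) shows that every large set contains a *fan*. This consists of a vertex $p$ and a large set $Z$ of its non-neighbours, each having a large common neighbourhood with $p$. We find one fan inside the set $Z$ of another, repeat this, and choose the common neighbours last. The result is an induced path $p_1y_1p_2y_2p_3\cdots$. Section 4 carries out this construction for trees.

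Several ingredients have precedents. Halving the clique number by passing to the common neighbourhood of a large clique is the strategy of [15]. Lemma 9 is a chromatic version of the Erdős–Hajnal greedy embedding argument; compare [8]. Section 5 is a quantitative version of Scott's argument [14], and it uses orderings by first ancestor as in [1].

## 2. Set-up

We write $N(v)$ and $N[v]$ for the open and closed neighbourhoods of $v$, and $N[S]=\bigcup_{v\in S}N[v]$. Two sets are *anticomplete* if they are disjoint and no edge joins them. For a tree $R$, let $R^*$ be obtained by subdividing every edge exactly once.

Suppose an integer $q\ge2$ and a real $m\ge1$ are given. For an integer $a\ge0$, call a vertex set $X$ **$a$-small** if $\chi(X)\le q^am$, and **$a$-large** otherwise. We use the following facts without further comment.

* A union of at most $q^j$ sets that are $a$-small is $(a+j)$-small.
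* Hence, deleting fewer than $q^j$ sets that are $a$-small from an $(a+j)$-large set leaves an $a$-large set. In particular we may delete $j$ such sets, since $j<q^j$.
* $X\setminus N(v)$ is $a$-small if and only if $X\setminus N[v]$ is. The two sets differ by at most an isolated vertex, and $q^am\ge1$.

**All exponents introduced below are independent of $G$, $q$ and $m$.**

Every forest is an induced subgraph of a tree, so it suffices to prove Theorem 3 for trees. Fix a tree $T$ with $t$ vertices, where we may assume $t\ge2$.

**Proposition 5.** *There is an integer $c_0=c_0(T)\ge0$ with the following property. Let $G$ be $T$-subdivision-free, let $q\ge\max(2,\omega(G))$ be an integer, and let $m\ge1$. If $\chi(N(v))\le m$ for every vertex $v$, then $\chi(G)\le q^{c_0}m$.*

We prove this in Section 5. For $T=P_t$ it is Gyárfás's path argument, which we recall now so that Theorem 1 does not depend on Section 5.

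Suppose $\chi(G)>2tm$. Let $G_0$ be a component of maximum chromatic number, and let $v_1\in V(G_0)$. Given $G_{i-1}$ and $v_i$ with $i<t$, let $G_i$ be a component of $G_{i-1}-N[v_i]$ of maximum chromatic number. Since $\chi(N[v_i])\le 2m$, we have $\chi(G_i)>2(t-i)m$. The graph $G_{i-1}$ is connected and meets $N[v_i]$, so it contains a vertex $v_{i+1}\in N(v_i)$ with a neighbour in $G_i$. Then $v_1\cdots v_t$ is an induced path, a contradiction. Thus for $P_t$ we may take $c_0=\lceil\log 2t\rceil$.

**Standing assumptions for Sections 3 and 4.** Let $G$ be $T$-subdivision-free, let $q\ge\max(2,\omega(G))$ and $m\ge1$, and suppose that the conclusion of Theorem 3 fails. Then:

**(A)** For every $a\ge0$, every $(a+c_0)$-large set $X$ contains a vertex $v$ such that $N(v)\cap X$ is $a$-large.

**(B)** Every $0$-large set contains a set $K$ with $|K|\le q$ such that $C(K)$ is $0$-small.

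Here (A) is Proposition 5, applied to $G[X]$ with $q^am$ in place of $m$. Statement (B) is the negation of the conclusion of Theorem 3. We must show that $V(G)$ is $c$-small for some $c=c(T)$.

## 3. Every large set contains a fan

Call $(A,Z)$ an **$a$-pair** if $Z$ is $a$-large and $N(z)\cap A$ is $a$-large for every $z\in Z$.

An **$a$-fan** is a triple $(p,A,Z)$ such that $(A,Z)$ is an $a$-pair, $A\subseteq N(p)$, and $Z\cap N[p]=\emptyset$. Its *apex* is the vertex $p$. It is *contained in* $X$ if $\{p\}\cup A\cup Z\subseteq X$.

**Lemma 6.** *Let $a\ge0$.*

1. *If $Y$ is $(a+2)$-large, then $Y\setminus N[v]$ is $a$-large for all vertices $v$ outside some $0$-small set.*
2. *If $(A,Z)$ is an $(a+2)$-pair, then for all vertices $v$ outside some $0$-small set there is $Z'\subseteq Z$ such that $(A\setminus N[v],Z')$ is an $a$-pair.*

*Proof.* In either part, suppose that the set of exceptional vertices is $0$-large, and choose $K$ inside it by (B).

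Any $(a+2)$-large set $Y$ is covered by $C(K)$ and the sets $Y\setminus N(v)$ for $v\in K$. These are at most $q+1\le q^2$ sets, and $C(K)$ is $0$-small. So $Y\setminus N[v]$ is $a$-large for some $v\in K$. In part 1 this is a contradiction.

In part 2, the same argument gives, for each $z\in Z$, a vertex $v(z)\in K$ such that $(N(z)\cap A)\setminus N[v(z)]$ is $a$-large. Since $|K|\le q$, there is $v\in K$ for which $Z'=\{z\in Z:v(z)=v\}$ is $a$-large. Then $v$ is not exceptional, a contradiction. ∎

When we choose a vertex $v$, to **protect** a set $Y$ means to choose $v$ outside the exceptional set of part 1, and then to replace $Y$ by $Y\setminus N[v]$. Protecting a pair is defined in the same way using part 2. Each protected object rules out one $0$-small set of choices, and its exponent drops by 2.

The next lemma provides long walks in which each step has a large set of choices and no three consecutive vertices form a triangle. Fix $X\subseteq V(G)$ and $b\ge0$. For $u\in X$ define
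$$\Gamma_0(u)=N(u)\cap X,\qquad \Gamma_{h+1}(u)=\{v\in N(u)\cap X:\ \Gamma_h(v)\setminus N[u]\text{ is }b\text{-large}\}.$$

**Lemma 7.** *For all $h\ge0$ and $e\ge b$, every $(e+c_0+3h)$-large set $W\subseteq X$ contains a vertex $u$ such that $\Gamma_h(u)\cap W$ is $e$-large.*

*Proof.* We use induction on $h$. The case $h=0$ is (A).

Assume the statement for $h$. Let $W$ be $(e+c_0+3h+3)$-large, and suppose that $\Gamma_{h+1}(u)\cap W$ is $e$-small for every $u\in W$. Define
$$W_0=W,\qquad W_{i+1}=\{u\in W_i:\ \Gamma_h(u)\cap W_i\text{ is }(e+2)\text{-large}\}.$$
By the induction hypothesis, each $W_i\setminus W_{i+1}$ is $(e+2+c_0+3h)$-small. The set $W$ is not a union of $q$ such sets, so $W_q\ne\emptyset$.

We construct pairwise adjacent vertices $u_0,\dots,u_q$ such that $u_i\in W_{q-i}$, and $u_i\notin\Gamma_{h+1}(u_j)$ whenever $j<i$. Start with any $u_0\in W_q$.

Suppose $u_0,\dots,u_i$ have been chosen, where $i<q$. Since $u_i\in W_{q-i}$, the set
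$$S=\Gamma_h(u_i)\cap W_{q-i-1}$$
is $(e+2)$-large. For $j<i$, the vertex $u_i$ is adjacent to $u_j$ but does not lie in $\Gamma_{h+1}(u_j)$. By the definition of $\Gamma_{h+1}$, the set $S\setminus N(u_j)$ is therefore $b$-small, and hence $e$-small.

Delete from $S$ the sets $S\setminus N(u_j)$ for $j<i$ and the sets $\Gamma_{h+1}(u_j)\cap W$ for $j\le i$. These are $2i+1<q^2$ sets, all $e$-small, so some vertex remains. It is adjacent to all of $u_0,\dots,u_i$ and can serve as $u_{i+1}$.

We obtain a clique of size $q+1>\omega(G)$, a contradiction. ∎

Order the vertices of $T$ as $\tau_1,\dots,\tau_t$ so that each $\tau_i$ with $i>1$ has exactly one earlier neighbour, its *parent*. A **partial copy of length $i$** in $X$ consists of:

* vertices $x_1,\dots,x_i\in X$ such that $\tau_j\mapsto x_j$ is an isomorphism from $T[\{\tau_1,\dots,\tau_i\}]$ to $G[\{x_1,\dots,x_i\}]$;
* *reservoirs* $S_j\subseteq N(x_j)\cap X$ for $j\le i$, with $S_j\cap N[x_l]=\emptyset$ for all $l\le i$ other than $j$.

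If $\tau_j$ is the parent of $\tau_{i+1}$, then any vertex of $S_j$ can serve as $x_{i+1}$. Since $G$ is $T$-free, there is no partial copy of length $t$.

Put $c_1=c_0+8t$.

**Lemma 8.** *For every $a\ge0$, every $(a+c_1)$-large set $X$ contains an $a$-fan.*

*Proof.* Suppose not. For $p\in X$, let
$$E(p)=\{z\in X\setminus N[p]:\ N(p)\cap N(z)\cap X\text{ is }a\text{-large}\}.$$
Then $E(p)$ is $a$-small, since otherwise $(p,N(p)\cap X,E(p))$ would be an $a$-fan.

Define the sets $\Gamma_h$ using $X$ and $b=a+5t$. Let $h_j=t-\operatorname{dist}_T(\tau_1,\tau_j)$, so $h_j\ge1$. For $i=1,\dots,t$ we construct a partial copy of length $i$ in $X$ in which each reservoir $S_j$ is an $(a+4t-2i)$-large subset of $\Gamma_{h_j}(x_j)$.

For $i=1$, Lemma 7 gives $x_1\in X$ such that $S_1=\Gamma_t(x_1)$ is $b$-large.

Suppose we have such a partial copy of length $i<t$, and let $\tau_j$ be the parent of $\tau_{i+1}$. Choose
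$$v\in S_j\setminus\big(E(x_1)\cup\dots\cup E(x_i)\big),$$
protecting $S_1,\dots,S_i$. This is possible because $S_j$ is $(a+2t)$-large and we must avoid only $2i$ sets, all $a$-small. Put $x_{i+1}=v$. The updated reservoirs $S_1,\dots,S_i$ are as required.

It remains to find $S_{i+1}$. Since $v\in\Gamma_{h_j}(x_j)$ and $h_{i+1}=h_j-1$, the set
$$S=\Gamma_{h_{i+1}}(v)\setminus N[x_j]$$
is $b$-large. Let $l\le i$ with $l\ne j$. Then $v\notin N[x_l]$ and $v\notin E(x_l)$. Hence $S\cap N[x_l]$, which is a subset of $N(v)\cap N(x_l)\cap X$, is $a$-small. Deleting these at most $t$ sets from $S$ leaves an $(a+4t)$-large set, which we take as $S_{i+1}$.

At $i=t$ we have a contradiction. ∎

## 4. From fans to induced trees

To keep different branches of a tree apart, we need two large sets, one of which is sparse to the other.

**Lemma 9.** *Let $f\ge3t$ and $g\ge0$. Every $(f+g+2t)$-large set $X$ has an $(f-3t)$-large subset $Z_1$ and an $(f+g)$-large subset $Z_2$, not necessarily disjoint, such that $N[v]\cap Z_2$ is $f$-small for every $v\in Z_1$.*

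*Proof.* Suppose not. For $i=0,\dots,t$ we construct a partial copy of length $i$ in $X$ whose reservoirs are $(f-1-2i)$-large, and such that
$$M=X\setminus N[\{x_1,\dots,x_i\}]$$
is $(f+g+2t-2i)$-large. The case $i=0$ is trivial.

Let $i<t$. Let $S$ be the reservoir belonging to the parent of $\tau_{i+1}$, or let $S=X$ if $i=0$. Then $S$ is $(f-2t)$-large. Let $Z_1$ be the set of vertices of $S$ that may be chosen while protecting $S_1,\dots,S_i$ and $M$. At most $t$ sets have been deleted, all $0$-small, so $Z_1$ is $(f-3t)$-large.

By our supposition with $Z_2=M$, there is $v\in Z_1$ such that $N[v]\cap M$ is $f$-large. Then $N(v)\cap M$ is $(f-1)$-large. Put $x_{i+1}=v$ and $S_{i+1}=N(v)\cap M$, and then update the protected sets.

At $i=t$ we have a contradiction. ∎

We phrase the construction of trees as a game. In the **$s$-game**, Builder picks vertices one at a time. Before each pick, Blocker names an $s$-small set, and that pick must lie outside it.

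A strategy for the $(s+2)$-game can be run in the $s$-game while also protecting one set and one pair. Builder simply pretends that Blocker named the union of the actual set and the two exceptional sets from Lemma 6. This union is $(s+2)$-small.

**Lemma 10.** *For every rooted tree $R$ and every $s\ge0$ there is an integer $a=a(R,s)$, depending only on $R$, $s$ and $T$, with the following property. For every $a$-fan $(p,A,Z)$, Builder has a strategy in the $s$-game to pick $|R^*|-1$ vertices of $A\cup Z$ that, together with $p$, induce a copy of $R^*$ with root $p$.*

*Proof.* We use induction on $|R|$. If $|R|=1$, take $a=0$.

Otherwise, delete an edge of $R$ incident with the root. Let $R_1$ be the component containing the root. Let $R_2$ be the other component, rooted at its end of the deleted edge. Then $R^*$ is obtained from $R_1^*$ and $R_2^*$ by adding one vertex adjacent to both roots. Set
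$$n=|R^*|,\qquad a_1=a(R_1,s+2),\qquad a_2=a(R_2,s+2),$$
$$e=\max(a_2+c_1,\ s),\qquad f=\max(a_1,\ e+2+3t),\qquad a=f+3n+2t. \tag{1}$$

Let $(p,A,Z)$ be an $a$-fan. By Lemma 9 with $g=3n$, there are an $(e+2)$-large set $Z_1\subseteq Z$ and an $(f+3n)$-large set $Z_2\subseteq Z$ such that $N[v]\cap Z_2$ is $f$-small for all $v\in Z_1$. Note that $(A,Z_2)$ is an $(f+3n)$-pair. Builder plays in four stages.

*Stage 1: the root of $R_2^*$.* By Lemma 8, the vertices of $Z_1$ that are not the apex of an $a_2$-fan contained in $Z_1$ form an $(a_2+c_1)$-small set. Since $Z_1$ is $(e+2)$-large, Builder can pick the apex $z$ of such a fan while avoiding Blocker's set and protecting the pair $(A,Z_2)$. Put $Y=N(z)\cap A$. This set is $a$-large because $z\in Z$.

*Stage 2: the rest of $R_2^*$.* Builder runs the inductive strategy for $R_2$ in the fan with apex $z$, protecting both $Y$ and the pair. This produces a set $S\subseteq Z_1$, containing $z$, that induces $R_2^*$ with root $z$.

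*Stage 3: the tree $R_1^*$.* At most $n$ vertices have been picked. So the protected pair is now an $(f+n)$-pair $(A\setminus N[S],Z_2')$ with $Z_2'\subseteq Z_2$. Since $S\subseteq Z_1$, the set $Z_2'\cap N[S]$ is a union of at most $n$ sets that are $f$-small. Hence
$$\big(p,\ A\setminus N[S],\ Z_2'\setminus N[S]\big)$$
is an $f$-fan, and so an $a_1$-fan. Builder runs the inductive strategy for $R_1$ in this fan, still protecting $Y$. This produces a set $S'$, anticomplete to $S$, such that $S'\cup\{p\}$ induces $R_1^*$ with root $p$.

*Stage 4: the connecting vertex.* The protected set $Y$ is now
$$(N(z)\cap A)\setminus N\big[(S\setminus\{z\})\cup S'\big].$$
It is $(a-2n)$-large, and so $s$-large. Builder picks a vertex $y$ in it outside Blocker's set.

The vertex $y$ lies outside $S\cup S'\cup\{p\}$, and its neighbours in that set are exactly $p$ and $z$. Also $\{p\}$ is anticomplete to $S$, because $S\subseteq Z$. Therefore $S\cup S'\cup\{p,y\}$ induces $R^*$ with root $p$. ∎

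**Proof of Theorem 3.** Root $T$ arbitrarily, and let $c=a(T,0)+c_1$. Suppose the conclusion of the theorem fails, so that the standing assumptions hold. Since $V(G)$ is $c$-large, Lemma 8 gives an $a(T,0)$-fan. By Lemma 10, $G$ contains $T^*$ as an induced subgraph. This is a subdivision of $T$, a contradiction.

For $T=P_t$, take the root to be an end of the path. Then $c_1=O(t)$. Throughout the recursion (1), $R_1$ is a single vertex, $s\le2t$ and $n<2t$. Each of the $t-1$ steps therefore increases $a$ by $O(t)$, so $c=O(t^2)$. ∎

This completes the proof of Theorem 1. For general trees it remains to prove Proposition 5.

## 5. Proof of Proposition 5

We now drop the standing assumptions (A) and (B). All graphs in this section have clique number at most $q$. A *$\rho$-ball* is the set of vertices at distance at most $\rho$ from a given vertex.

We define certain induced subtrees recursively.

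* A **$0$-bush from $v$** is an induced path with end $v$, possibly of length zero.
* An **$(h+1)$-bush from $v$** is an induced subtree consisting of a path from $v$ to a vertex $w$ (possibly $w=v$) and $t$ further $h$-bushes, one from each of $t$ neighbours of $w$. These $t+1$ parts are pairwise disjoint.

A $t$-bush contains an induced subdivision of the complete $t$-ary tree of height $t$, and hence one of $T$.

Bushes can be extended along paths. Let $F$ be an $h$-bush from $y$, and let $P$ be an induced path from $x$ to $y$ with $P-y$ anticomplete to $F-y$. Then $P\cup F$ is an $h$-bush from $x$.

### 5.1 A branching lemma

Fix a graph $H$, a vertex $v$ and an integer $\rho\ge2$. Let $L_i$ be the set of vertices at distance exactly $i$ from $v$.

For $i\le j$, a vertex $y\in L_j$ is a *descendant* of $x\in L_i$ if its distance from $x$ is $j-i$. Let $D(x)$ be the set of descendants of $x$ in $L_\rho$. Define
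$$D^+(x)=D(x)\quad(x\in L_1),\qquad D^+(x)=\bigcup_{x'\in N[x]\cap L_i}D(x')\quad(x\in L_i,\ 2\le i\le\rho).$$

A *descending path* is a path $x_1\cdots x_\rho$ with $x_i\in L_i$ for each $i$. A *branch* is the vertex set of a descending path, possibly together with further vertices of $L_\rho$.

**Lemma 11.** *Let $\lambda$ be a monotone subadditive function on the subsets of $L_\rho$ with $\lambda(\emptyset)=0$. Let $\theta>0$, let $\ell,n\ge1$ be integers, and put $\kappa(\ell,n)=4\ell+n+1$. Let $\mathcal B$ be a family of branches, each with at most $n$ vertices. Suppose that:*

1. *$\lambda(D^+(x))\le\theta$ for all $x\in L_1\cup\dots\cup L_\rho$;*
2. *every $Z\subseteq L_\rho$ with $\lambda(Z)>\theta$ contains a vertex $z$ such that every descending path ending at $z$ becomes a member of $\mathcal B$ after adding a suitable, possibly empty, subset of $Z$;*
3. *$\lambda(L_\rho)>q^{\kappa(\ell,n)}\theta$.*

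*Then $\mathcal B$ has $\ell$ pairwise anticomplete members.*

*Proof.* Enumerate $L_1$ as $u_1,u_2,\dots$. The *index* of a vertex of $L_1\cup\dots\cup L_\rho$ is the least $i$ such that it is a descendant of $u_i$. By condition 1, the vertices of $L_\rho$ with any one index form a set of $\lambda$-value at most $\theta$.

Put $M=(q+1)^\ell$. Then $M(Mn+2)\le q^{\kappa(\ell,n)}$. For an interval $I$ of indices, let $Z(I)$ be the set of vertices of $L_\rho$ with index in $I$. By condition 3, we can greedily choose consecutive intervals $I_1<\dots<I_M$ with
$$(Mn+1)\theta<\lambda(Z(I_j))\le(Mn+2)\theta.$$

We choose branches $B_M,B_{M-1},\dots,B_1$ in this order. To choose $B_j$, delete from $Z(I_j)$ all sets $D^+(x')$ with $x'\in B_{j+1}\cup\dots\cup B_M$. The remaining set $Z$ has $\lambda(Z)>\theta$. Take $z\in Z$ as in condition 2, and let $i$ be its index. Take a descending path from $u_i$ to $z$; all its vertices have index $i$. Enlarge it to a member $B_j$ of $\mathcal B$ using vertices of $Z$.

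All vertices of $B_j$ have index in $I_j$, so the branches are disjoint. Suppose that $x\in B_j\cap L_i$ is adjacent to $x'\in B_{j'}\cap L_{i'}$, where $j<j'$.

* If $i'=i+1$, then the index of $x'$ is at most that of $x$. This contradicts $I_j<I_{j'}$.
* If $i'=i-1$, or if $i'=i\ge2$, then $D(x)\subseteq D^+(x')$. This is impossible, because $B_j$ meets $D(x)$ and was chosen to avoid $D^+(x')$.

So all edges between different branches lie within $L_1$. By Ramsey's theorem, since $M\ge\binom{q+\ell-1}{\ell-1}$, some $\ell$ of the $M$ first vertices are pairwise nonadjacent. Their branches are pairwise anticomplete. ∎

### 5.2 Graphs with small balls

An **$h$-hub** of a graph $H$ is a nonempty connected set $S$ with the following property: for every $y\notin S$ with a neighbour in $S$, the graph $H[S\cup\{y\}]$ contains an $h$-bush from $y$. Every singleton is a $0$-hub.

**Lemma 12.** *Let $C_1,\dots,C_{2t+1}$ be pairwise anticomplete connected sets, and let $p$ be a vertex outside them with a neighbour in each. Suppose that each $C_i$ contains an $h$-hub $S_i$, and that no vertex has neighbours in two of the sets $S_i$. Then $\{p\}\cup C_1\cup\dots\cup C_{2t+1}$ is an $(h+1)$-hub.*

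*Proof.* Let $y$ lie outside this set and have a neighbour in it. If $y$ has neighbours in at least $t+1$ of the sets $C_i$, let $w=y$ and let $P$ be the one-vertex path $y$. Otherwise let $w=p$, and let $P$ be an induced path from $y$ to $p$ whose interior is empty or lies in a single $C_i$.

In both cases, at least $t+1$ of the sets $C_i$ contain a neighbour of $w$ and are anticomplete to $P-w$. For at least $t$ of these, $w$ has no neighbour in $S_i$.

For each of $t$ such indices $i$, take a shortest path $w\,x_i\cdots y_i\,s_i$ from $w$ to $S_i$ in $H[C_i\cup\{w\}]$, where possibly $x_i=y_i$. There is an $h$-bush from $y_i$ in $S_i\cup\{y_i\}$. It extends along this path to an $h$-bush from $x_i$, in which $x_i$ is the only neighbour of $w$. These $t$ bushes and $P$ form an $(h+1)$-bush from $y$. ∎

**Lemma 13.** *There are integers $\rho_0\ge1$ and $c_2\ge0$, depending only on $T$, with the following property. If $H$ is $T$-subdivision-free and every $\rho_0$-ball of $H$ is $0$-small, then $V(H)$ is $c_2$-small.*

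*Proof.* We may assume that $H$ is connected. For $h=0,\dots,t$ we define constants $n_h,d_h,b_h$, depending only on $T$, and prove the following.

> The set $F_h$ of vertices at distance more than $d_h$ from every $h$-hub of size at most $n_h$ is $b_h$-small.

The constants do not depend on $\rho_0$, and we take $\rho_0=\max_{h\le t}(d_h+4n_h)$. For $h=0$, take $n_0=1$ and $d_0=b_0=0$, so that $F_0=\emptyset$.

Assume the statement for some $h<t$. Put
$$n=n_h,\qquad d=d_h+4n,\qquad r=3d+1,\qquad \kappa=\kappa(2t+1,r),\qquad Q=q^{\kappa+1},$$
$$n_{h+1}=1+(2t+1)(r+n),\qquad d_{h+1}=r^2,\qquad b_{h+1}=1+\max\big(b_h,(\kappa+1)r\big).$$

Choose a maximal family of $h$-hubs of size at most $n$ whose pairwise distances exceed $2n$, and mark one vertex in each. By maximality, every vertex outside $F_h$ is within distance $d$ of a marked vertex. Let $\lambda(Z)$ be the number of marked vertices in $Z$.

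*Claim.* For every $x\in F_{h+1}$, the $r$-ball about $x$ has at most $Q^r$ marked vertices.

Suppose not. Call $(p,\rho)$ *heavy* if the $\rho$-ball about $p$ has more than $Q^\rho$ marked vertices. This forces $\rho>n$, since an $n$-ball has at most one marked vertex.

Start from the heavy pair $(x,r)$. As long as possible, replace the current pair $(p,\rho)$ by a heavy pair $(p',\rho-1)$ with $p'$ in the $\rho$-ball about $p$. We end with a heavy pair $(p,\rho)$ such that $\operatorname{dist}(x,p)\le r^2$. Moreover, every $(\rho-1)$-ball centred within distance $\rho$ of $p$ has at most $\theta=Q^{\rho-1}$ marked vertices.

Apply Lemma 11 to the distance levels from $p$, with $\mathcal B$ the family of descending paths that end at marked vertices. These have at most $r$ vertices. Condition 1 holds because $D^+(u)$ lies in the $(\rho-1)$-ball about $u$. Condition 2 is immediate. Condition 3 holds because $\lambda(L_\rho)>(Q-1)\theta\ge q^\kappa\theta$.

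We obtain pairwise anticomplete descending paths $B_1,\dots,B_{2t+1}$. They end at the marked vertices of distinct hubs $S_1,\dots,S_{2t+1}$ of our family.

Every vertex of $N[S_i]$ is at distance at least $\rho-n>0$ from $p$. If such a vertex lay on $B_j$ with $j\ne i$, it would be within distance $n$ of $S_j$. This would give $\operatorname{dist}(S_i,S_j)\le n+1\le2n$, which is false. Hence the connected sets $C_i=B_i\cup S_i$ are pairwise anticomplete and avoid $p$. No vertex has neighbours in two of the $S_i$, since their distances exceed 2.

By Lemma 12, $p$ lies in an $(h+1)$-hub of size at most $n_{h+1}$. This contradicts $x\in F_{h+1}$ and proves the claim.

Now let $X=F_{h+1}\setminus F_h$. Assign to each $x\in X$ a marked vertex $\varphi(x)$ within distance $d$. Each fibre of $\varphi$ lies in a $d$-ball, so it is $0$-small.

Form a graph on $\varphi(X)$ by joining two vertices when some edge of $H$ joins their fibres. The vertex $\varphi(x)$ and all its neighbours in this graph are within distance $3d+1=r$ of $x$ in $H$. By the claim, this graph has maximum degree less than $Q^r$, so it is $Q^r$-colourable. Thus $\chi(X)\le Q^rm$, and $F_{h+1}\subseteq X\cup F_h$ is $b_{h+1}$-small. This completes the induction.

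Finally, put $c_2=b_t$. If $V(H)$ is $c_2$-large, then $F_t\ne V(H)$, so there is a $t$-hub $S$ of size at most $n_t$. It lies in a $\rho_0$-ball, so it is $0$-small, and hence $S\ne V(H)$. Since $H$ is connected, some vertex outside $S$ has a neighbour in $S$. So $H$ contains a $t$-bush, a contradiction. ∎

### 5.3 Graphs with small neighbourhoods

Let $G$ satisfy the hypotheses of Proposition 5. Then every closed neighbourhood is $1$-small. Applying Lemma 13 to $G[Z]$ with $q^em$ in place of $m$ gives the following.

**(C)** For every $e\ge0$ and every $(e+c_2)$-large set $Z$, some $\rho_0$-ball of $G[Z]$ is $e$-large.

**Lemma 14.** *For all $h\ge0$ and $\rho\ge1$ there are integers $\alpha(h,\rho)$ and $\nu(h,\rho)$, depending only on $h$, $\rho$ and $T$, with the following property. Let $H$ be an induced subgraph of $G$ and let $v\in V(H)$. If the $\rho$-ball of $H$ about $v$ is $\alpha(h,\rho)$-large, then $H$ contains an $h$-bush from $v$ with at most $\nu(h,\rho)$ vertices.*

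*Proof.* We use induction on $h$ and, for fixed $h$, on $\rho$. If $h=0$ or $\rho=1$, take $\alpha=\nu=1$. The first case is trivial and the second is vacuous.

Let $h\ge1$ and $\rho\ge2$. Put
$$a=\alpha(h,\rho-1),\qquad b=\max\big(a+1,\ \alpha(h-1,\rho_0+1)+c_2\big),\qquad n=\rho+\nu(h-1,\rho_0+1),$$
$$\alpha(h,\rho)=b+\kappa(t,n)+1,\qquad \nu(h,\rho)=\max\big(\rho+\nu(h,\rho-1),\ 1+tn\big).$$

Take distance levels $L_i$ from $v$ in $H$. Let $\mathcal B$ be the family of branches with at most $n$ vertices that contain an $(h-1)$-bush from their vertex in $L_1$. We check the conditions of Lemma 11 with $\lambda=\chi$, $\theta=q^bm$ and $\ell=t$.

*Condition 1.* For $x\in L_i$ with $1\le i\le\rho$, choose a neighbour $x^-\in L_{i-1}$. Let $H_x$ be the subgraph induced on
$$\{x\}\cup\big((L_i\cup\dots\cup L_\rho)\setminus N(x^-)\big).$$
An $h$-bush from $x$ in $H_x$ extends, along a shortest path through $x^-$, to an $h$-bush from $v$. This adds at most $\rho$ vertices. By induction on $\rho$, we may therefore assume that for every such $x$ the $(\rho-1)$-ball of $H_x$ about $x$ is $a$-small. This ball contains $D(x)$, so every $D(x)$ is $a$-small.

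Now let $i\ge2$ and $x'\in N[x]\cap L_i$. If $x'$ is adjacent to $x^-$, then $D(x')\subseteq D(x^-)$. Otherwise $x'\in V(H_x)$, and $D(x')$ lies within distance $1+\rho-i\le\rho-1$ of $x$ in $H_x$. Thus $D^+(x)$ is covered by two $a$-small sets, so it is $b$-small.

*Condition 2.* Let $Z\subseteq L_\rho$ be $b$-large. By (C), there is $z\in Z$ whose $\rho_0$-ball in $G[Z]$ is $\alpha(h-1,\rho_0+1)$-large.

Let $x_1\cdots x_{\rho-1}z$ be any descending path ending at $z$. The $(\rho_0+1)$-ball about $x_{\rho-1}$ in $G[Z\cup\{x_{\rho-1}\}]$ contains the ball just found. By induction on $h$, this graph contains an $(h-1)$-bush from $x_{\rho-1}$ with at most $\nu(h-1,\rho_0+1)$ vertices. The bush extends along the path to a bush from $x_1$. So the path and the bush together form a member of $\mathcal B$.

*Condition 3.* By induction on $\rho$, we may assume that the $(\rho-1)$-ball about $v$ is $a$-small. Then $L_\rho$ is $(b+\kappa(t,n))$-large.

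Lemma 11 now gives $t$ pairwise anticomplete members of $\mathcal B$. The vertex $v$ is adjacent only to the first vertex of each. Their bushes together with $v$ therefore form an $h$-bush from $v$ with at most $1+tn$ vertices. ∎

**Proof of Proposition 5.** Put $c_0=\alpha(t,\rho_0)+c_2$. If $V(G)$ is $c_0$-large, then by (C) some $\rho_0$-ball of $G$ is $\alpha(t,\rho_0)$-large. By Lemma 14, $G$ contains a $t$-bush, and hence an induced subdivision of $T$. This is a contradiction. ∎

This completes the proofs of Theorem 3, Corollary 4 and Theorem 2.
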